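# The trivial zero conjecture for the symmetric square of a Hilbert modular form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a non-CM Hilbert modular form over a totally real field, nearly ordinary and of Iwahori level at the $r$ primes above $p$. We prove that its symmetric square $p$-adic $L$-function vanishes to order at least $r$ at the exceptional point, and that its $r$-th derivative is given by Greenberg's conjectural formula. There is no condition on the field, the prime, the tame level or the residual representation. The proof expresses both the cyclotomic derivative and the weight derivative as the same $p$-adic average of Gross regulators of CM fields.

## 1. Introduction

### 1.1. The theorem

Let $F$ be totally real of degree $d$. Let $p$ be any prime and $\mathfrak p_1,\dots,\mathfrak p_r$ the primes above it. Write $F_i,\mathcal O_i,\varpi_i,q_i$ for the completion, its integers, a uniformizer and the residue cardinality. On $F_p^\times=\prod F_i^\times$ we have the homomorphisms $\mathrm{ord}_i$ and $\log_i=\log_p\circ N_{F_i/\mathbb Q_p}$.

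Fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. Any finite set of complex numbers then lies in a finite extension of $\mathbb Q_p$, so we need not divide by periods.

Let $G=\mathrm{GL}_2$, with centre $Z$ and upper triangular Borel subgroup $B=AN$. A bar denotes the image modulo $Z$. Put $a(y)=\mathrm{diag}(y,1)$ and $t_i=a(\varpi_i)$.

**The form.** Let $V=\bigotimes_{\sigma:F\to\mathbb R}\mathrm{Sym}^{k_\sigma-2}\otimes\det^{(w-k_\sigma+2)/2}$, with $k_\sigma\ge2$ and $k_\sigma\equiv w \pmod 2$. View its highest weight $\lambda$ as a character of $A(F_p)$. Let $\pi$ be a non-CM cuspidal representation of $G(\mathbb A_F)$ with central character $\omega$, such that $\pi_\infty$ is the discrete series with the infinitesimal and central characters of $V$. Assume:

> **(Ord)** For each $i$, the operator $U_i=\lambda(t_i)\sum_{x\in\mathcal O_i/\mathfrak p_i}\left(\begin{smallmatrix}\varpi_i&x\\0&1\end{smallmatrix}\right)$ has a $p$-adic unit eigenvalue $\alpha_i$ on the Iwahori invariants of $\pi_i$.

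Define unramified characters $\mu_i,\nu_i$ by $\alpha_i=\lambda(t_i)q_i^{1/2}\mu_i(\varpi_i)$ and $\nu_i=\mu_i^2\omega_i^{-1}$. The character $\hat\omega(z)=\omega(z)\lambda(z_p)$ of the finite ideles is trivial on $F^\times$, hence unit-valued. It follows that $\nu_i(\varpi_i)$ has negative valuation.

**The $p$-adic $L$-function.** Fix the standard additive character $\mathbf e$ of $\mathbb A_F/F$. For a local character $\mu$ put
$$\mathcal E(s,\mu)=\frac{L(s,\mu)}{\varepsilon(s,\mu)L(1-s,\mu^{-1})}.$$
Let $L^{(p)}$ denote an $L$-function without its factors at $p$ and $\infty$. For a finite order Hecke character $\theta$, the modified $L$-functions of Coates and Perrin-Riou are
$$\mathbf L(s,\theta)=\prod_i\mathcal E(s,\theta_i)\cdot L^{(p)}(s,\theta),$$
$$\mathbf L(s,\mathrm{Ad}\,\pi\otimes\theta)=\prod_i\mathcal E(s,\theta_i)\mathcal E(s,\nu_i\theta_i)\cdot L^{(p)}(s,\mathrm{Ad}\,\pi\otimes\theta).$$
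Here $\mathrm{Ad}\,\pi=\mathrm{Sym}^2\pi\otimes\omega^{-1}$ is cuspidal on $\mathrm{GL}_3$ [GJ], so $L^{(p)}(1,\mathrm{Ad}\,\pi\otimes\theta)$ is finite and nonzero [JS]. So is $\mathcal E(1,\nu_i\theta_i)$. The factor $\mathcal E(1,\theta_i)$ vanishes exactly when $\theta_i=1$. When this happens for all $i$, put
$$\mathbf L^*(\,\cdot\,)=\lim_{s\to1}\mathbf L(s,\,\cdot\,)\Big/\prod_i(1-q_i^{s-1}).$$

For example, if $p$ is unramified in $F$, then $\mathbf L^*(\mathrm{Ad}\,\pi)$ is $L(1,\mathrm{Ad}\,\pi)$ times one factor for each $i$. The factor is $(1-\nu_i(\varpi_i)^{-1})(1-q_i^{-1}\nu_i(\varpi_i)^{-1})$ if $\pi_i$ is unramified, and $-q_i$ if $\pi_i$ is special.

Let $\Gamma$ be the Galois group of the cyclotomic $\mathbb Z_p$-extension of $F$, and $\langle\cdot\rangle:\Gamma\to1+2p\mathbb Z_p$ its cyclotomic character. Let $\hat\Gamma$ be its group of finite order characters, viewed as Hecke characters through arithmetic Frobenius. Let $\Lambda$ be obtained from $\mathbb Z_p[[\Gamma]]\otimes\overline{\mathbb Q}_p$ by inverting the elements that vanish at no $\chi\in\hat\Gamma$.

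**The $\mathcal L$-invariant.** Let $\rho_\pi$ be the $p$-adic Galois representation of $\pi$ and $\mathfrak g=\mathrm{Ad}^0\rho_\pi$. At $\mathfrak p_i$ the ordinary line determines a Borel subalgebra $\mathfrak b_i\subset\mathfrak g$ with nilradical $\mathfrak n_i$, and $\mathfrak b_i/\mathfrak n_i$ is trivial. Let $\mathcal H\subset H^1(F,\mathfrak g)$ consist of the classes, unramified almost everywhere, that lie in $H^1(F_i,\mathfrak b_i)\subset H^1(F_i,\mathfrak g)$ for all $i$. Projection and local class field theory give a map
$$\mathrm{gr}:\mathcal H\to\mathrm{Hom}(F_p^\times,\overline{\mathbb Q}_p).$$
There is a unique matrix $(\mathcal L_{ij})$ such that
$$\log_j-\sum_i\mathcal L_{ij}\,\mathrm{ord}_i\in\mathrm{gr}(\mathcal H)\qquad(1\le j\le r).\tag{1}$$
Uniqueness is shown in §2, and existence in §§6–7. Put $\mathcal L(\pi)=\det(\mathcal L_{ij})$.

This is Greenberg's invariant [Gr], [H3]. If one first induces to $\mathbb Q$, the invariant is divided by the product of the residue degrees and $\mathbf L^*$ is multiplied by it.

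**Theorem A.** *Let $\pi$ be as above.*

*(i) Let $\psi$ be a totally even finite order character unramified at $p$. There is a unique $\mathcal G_\psi\in\Lambda$ with $\mathcal G_\psi(\chi)=\mathbf L(1,\mathrm{Ad}\,\pi\otimes\psi\chi)$ for all $\chi\in\hat\Gamma$. The function $L_p(s,\mathrm{Ad}\,\pi\otimes\psi)=\mathcal G_\psi(\langle\cdot\rangle^{1-s})$ vanishes at $s=1$ to order at least $\#\{i:\psi(\mathfrak p_i)=1\}$.*

*(ii) Greenberg's formula holds:*
$$L_p(s,\mathrm{Ad}\,\pi)=\mathcal L(\pi)\,\mathbf L^*(\mathrm{Ad}\,\pi)\,(s-1)^r+O\big((s-1)^{r+1}\big).$$

This applies to every non-CM modular elliptic curve over $F$ with good ordinary or multiplicative reduction at each prime above $p$.

**Corollary B.** *Suppose $\pi$ comes from an elliptic curve with multiplicative reduction at every $\mathfrak p_i$, with Tate periods $Q_i$. Then the formula holds with $\mathcal L(\pi)=\prod_i\log_i(Q_i)/\mathrm{ord}_i(Q_i)$. If $p$ also splits completely in $F$, the order of vanishing is exactly $[F:\mathbb Q]$.*

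Greenberg also expects that $\mathcal L(\pi)$ never vanishes. We do not prove this in general.

### 1.2. Earlier results

For $F=\mathbb Q$, where $r=1$, the formula is known. The Steinberg case goes back to unpublished work of Greenberg and Tilouine. It was extended to $\mathrm{GL}_3/\mathbb Q$, under some hypotheses, by Barrera Salazar, Graham and Williams [BGW]. The good ordinary case is due to Dasgupta [Da], building on work of Hida. Harron [Ha] treated CM forms over $\mathbb Q$.

For general $F$, Wu and Rosso constructed the $p$-adic $L$-function (see [Ro]), and Hida computed Greenberg's invariant (see [H3]). The best previous result on the formula that I know is Rosso's [Ro]. It assumes that:

- $p\ge3$ and there is only one prime above $p$;
- $\pi$ has parallel weight two and trivial character, and is Steinberg at $p$;
- the tame level is squarefree and divisible by the primes above $2$.

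Rosso obtains some examples of higher order by base change. He points out that the Greenberg–Stevens method does not go past the first derivative, and that Dasgupta's method does not extend to general $F$.

Theorem A(ii) removes all of these assumptions. It covers zeros of every order and primes of good ordinary reduction.

### 1.3. The method

Our argument has a parallel in the work of Rivero [Ri], who proves a Gross–Stark formula for the adjoint of a weight one form by trading a cyclotomic derivative for weight derivatives. His key point is that one $p$-unit, the derived Beilinson–Flach class, governs both derivatives. The $\mathcal L$-invariant then appears as a ratio of logarithms and valuations, and an unknown period cancels.

In our setting there is no Beilinson–Flach class, and no $p$-unit attached to $\pi$. We use a trace formula to replace $\pi$ by a $p$-adic limit of sums over CM extensions $K_\gamma/F$. We then compare the cyclotomic and weight derivatives using the $p$-units of each $K_\gamma$. Let $\mathcal L(K)$ be Gross's regulator, and $m_\gamma$ the elliptic terms of the trace formula for $(\prod U_i)^n$, localized at $\pi$. We show that
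$$\frac{L_p^{(r)}(1,\mathrm{Ad}\,\pi)}{r!\,\mathbf L^*(\mathrm{Ad}\,\pi)}=\lim_n\sum_\gamma m_\gamma\,\mathcal L(K_\gamma)=\mathcal L(\pi).\tag{2}$$
**Throughout, $\lim_n$ is a $p$-adic limit along $n=1!,2!,3!,\dots$**

The first equality combines the formula of Zagier and Jacquet–Zagier [Z], [JZ] with the Gross–Stark theorem of Dasgupta, Kakde and Ventullo [DKV]. Zagier's kernel was used for $p$-adic interpolation over $\mathbb Q$ by Guerzhoy [Gu].

The second equality is a trace formula for the Jacobian determinant of the $U_i$-eigenvalues in a Hida family. It uses a cup product of $r$ logarithmic cocycles, in the spirit of Spieß [S1].

## 2. Preliminaries

**Uniqueness in (1).** It suffices to show that $x\in\mathcal H$ is zero if $\mathrm{gr}(x)$ is unramified. The character $\mathfrak n_i$ has positive Hodge–Tate weights $k_\sigma-1$, so $H^1(F_i,\mathfrak n_i\otimes B_{\rm dR}^+)=0$. Hence $x$ is de Rham at each $\mathfrak p_i$. Every $\pi_v$ is generic, so $H^1_g=H^1_f$ for $\mathfrak g$ at every finite place [NT, §1]. Finally, $H^1_f(F,\mathfrak g)=0$ for non-CM $\pi$, by Newton and Thorne [NT].

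**Gross regulators.** Let $K/F$ be a CM quadratic extension in which all $\mathfrak p_i$ split, with character $\eta_K$. Choose $F$-embeddings $K\to F_i$. The $p$-units of $K$ of relative norm one form a group of rank $r$. It embeds in $F_p^\times$, and its valuations span $\mathbb Q^r$. So there is a unique matrix $\mathcal L_{ij}(K)$ such that each
$$\kappa_j^K=\log_j-\sum_i\mathcal L_{ij}(K)\,\mathrm{ord}_i\tag{3}$$
vanishes on this group. Its determinant $\mathcal L(K)$ does not depend on the embeddings.

**Lemma 1.** *Fix $\psi$ as in Theorem A. There is $\mathcal G_{K,\psi}\in\Lambda$ with $\mathcal G_{K,\psi}(\chi)=\mathbf L(1,\eta_K\psi\chi)$, and it has the following properties.*

*(a) There are $H\in\Lambda^\times$ and a finite extension $E/\mathbb Q_p$, both independent of $K$, with $H\mathcal G_{K,\psi}\in\mathcal O_E[[\Gamma]]$.*

*(b) $\mathcal G_{K,\psi}(\langle\cdot\rangle^{1-s})$ vanishes at $s=1$ to order at least $\#\{i:\psi(\mathfrak p_i)=1\}$.*

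*(c) $\mathcal G_{K,1}(\langle\cdot\rangle^{1-s})=\mathcal L(K)\mathbf L^*(\eta_K)(s-1)^r+O((s-1)^{r+1})$.*

*Proof.* The functional equation reads
$$\mathbf L(1,\eta_K\psi\chi)=C\,u_K\,\chi(\mathfrak a_K)\,L^{(p)}(0,\eta_K\psi^{-1}\chi^{-1}).$$
Here $C\ne0$ depends only on $d$, the ideal $\mathfrak a_K$ is prime to $p$, and $u_K=\prod_{v\nmid p\infty}\varepsilon(1,\eta_{K,v}\psi_v)$. Where $\psi$ ramifies, the local factor has finitely many possible values. Elsewhere it is a value of $\psi$ times a square root of $\pm q_v^k$. So the $u_K$ are bounded and lie in a fixed $E$. For $\psi=1$ the same functional equation gives $\mathbf L^*(\eta_K)=Cu_KL(0,\eta_K)$.

Deligne and Ribet [DR] construct $\zeta\in\Lambda$ with $\zeta(\chi)=L^{(p)}(0,\eta_K\psi^{-1}\chi)$. It lies in $\mathcal O_E[[\Gamma]]$ unless $\eta_K\psi^{-1}$ times the Teichmüller character factors through $\Gamma$. This happens for at most two fields $K$. That proves existence and (a).

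Part (b) is the known lower bound for the order of vanishing of $\zeta(\langle\cdot\rangle^{-s})$ at $s=0$ [CD], [S2]. For $\psi=1$, the main theorem of [DKV] says that
$$\zeta(\langle\cdot\rangle^{-s})=(-s)^r\mathcal L(K)L(0,\eta_K)+O(s^{r+1}).$$
Replacing $s$ by $1-s$ gives (c). ∎

## 3. Two computations at $\mathfrak p_i$

Test functions are smooth, transform by $\omega^{-1}$ under $Z$, and are compactly supported modulo $Z$. In this section we mostly drop the index $i$.

Let $\theta$ be a finite order character of $F_i^\times$ with $\theta(-1)=1$, trivial on $1+\mathfrak p^c$ for some $c\ge1$. Put $\xi=\theta|\cdot|^s$ and $m=2c$. Let $I_m\subset G(\mathcal O)$ consist of the matrices that are upper triangular modulo $\mathfrak p^m$.

Let $f_{i,n}$ be supported on $ZI_mt^nI_m$, with value $\lambda(t)^n\omega(z)^{-1}/\mathrm{vol}(\bar I_m)$ on $zI_mt^nI_m$. It acts by projecting to $I_m$-invariants and then applying $U^n$. The operator $U$ lowers the level from $I_k$ to $I_{k-1}$ for $k\ge2$. So the image of $f_{i,n}$ is $I_1$-fixed when $n\ge m$.

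For $g$ with bottom row $(x,y)$ put
$$\varphi_i(g)=\begin{cases}\xi(\det g/xy)&\text{if }xy\ne0\text{ and }\mathrm{ord}(x/y)=c,\\0&\text{otherwise.}\end{cases}$$
This function is right $I_m$-invariant and satisfies
$$\varphi_i\big(\left(\begin{smallmatrix}a&*\\0&b\end{smallmatrix}\right)g\big)=\xi(a/b)\varphi_i(g).\tag{4}$$

**Lemma 2.** *Let $n\ge1$. The function $g\mapsto f_{i,n}(g^{-1}\gamma g)$ is zero unless $\gamma=z\,h\,a(u\varpi^n)h^{-1}$ with $z\in Z$, $h\in G(F_i)$ and $u\in\mathcal O^\times$. In that case it is supported on $\coprod_{k\in\mathbb Z}ht^kZI_m$, with value $\lambda(t)^n\omega(z)^{-1}/\mathrm{vol}(\bar I_m)$. If moreover $\gamma$ has lower left entry $1$ and discriminant $\Delta$, then*
$$\int_{\bar G(F_i)}f_{i,n}(g^{-1}\gamma g)\varphi_i(g)\,dg=\lambda(t)^n\omega(z)^{-1}\xi(\sqrt\Delta).$$

*Proof.* The set $G/ZI_m$ consists of the oriented paths of length $m$ in the Bruhat–Tits tree. The condition $g^{-1}\gamma g\in ZI_mt^nI_m$ says that $\gamma$ shifts the path $g$ by $n$ steps along an oriented geodesic containing it. Equivalently, $\gamma$ is hyperbolic of translation length $n$ and the path lies along its oriented axis. This gives the first assertions.

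For the last, take the columns of $h$ to be eigenvectors $(x_1,1)^t$ and $(x_2,1)^t$. Then $\det h=x_1-x_2=\pm\sqrt\Delta$. In $\sum_k\varphi_i(ht^k)$ only $k=c$ contributes, and it gives $\xi(\det h)$. ∎

Now let $v$ be any place, $\Pi$ a generic essentially unitary representation of $G(F_v)$, and $\varphi_v$ a section satisfying (4). For $W$ in the $\mathbf e$-Whittaker model of $\Pi$ and $W'$ in the $\mathbf e^{-1}$-Whittaker model of $\Pi^\vee$, put
$$\Psi(W,W')=\int_{ZN\backslash G}WW'\varphi_v,\qquad\langle W,W'\rangle=\int_{F_v^\times}W(a(y))W'(a(y))\frac{dy}{|y|}.$$
The second pairing is $G(F_v)$-invariant, and the first converges near $s=1$. Summing over dual bases, put
$$\mathcal I_{\Pi,v}(s)=\sum_W\Psi(\Pi(f_v)W,W^\vee).$$

**Lemma 3.** *For the data $f_{i,n},\varphi_i$ we have $\lim_n\mathcal I_{\pi,i}(1)=C_i\,\mathcal E(1,\nu\theta)$, where $C_i\ne0$ is independent of $\theta$ and $c$.*

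*Proof.* On $\pi_i^{I_m}$ the eigenvalue $\alpha$ of $U$ is simple. The other possible eigenvalues, $\alpha/\nu(\varpi)$ and $0$, are non-units. So $U^n$ tends to the projector onto the $\alpha$-eigenline.

This line is spanned by an $I_1$-fixed vector $W_0$ with $W_0(a(y))=\mu(y)|y|^{1/2}1_{\mathfrak d^{-1}}(y)$, where $\mathfrak d$ is the local different. Put
$$W_0'(g)=\omega(\det g)^{-1}W_0(a(-1)g),\qquad\mathsf w=\begin{pmatrix}0&\varpi^{-c}\\\varpi^c&0\end{pmatrix},\qquad W^*=\mathsf wW_0'.$$
The element $\mathsf w$ normalizes $I_m$ and conjugates $t^{-1}$ to $\varpi^{-1}t$. Hence $W^*$ is an $\alpha$-eigenvector of the transpose of $U$. The limit is therefore $\Psi(W_0,W^*)/\langle W_0,W^*\rangle$.

Let $g_0=\left(\begin{smallmatrix}1&0\\\varpi^c&1\end{smallmatrix}\right)\in I_1$. Then $g_0\mathsf w=\left(\begin{smallmatrix}-1&\varpi^{-c}\\0&1\end{smallmatrix}\right)g_0$. With $dy$ self-dual, it follows that
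$$\begin{aligned}Z(\xi)&:=\int W_0(a(y)g_0)W^*(a(y)g_0)\,\xi(y)\frac{dy}{|y|^2}\\&=\int_{\mathfrak d^{-1}}\mathbf e(-\varpi^{-c}y)(\nu\xi)(y)\frac{dy}{|y|}=(\nu\xi)(\varpi)^c\,\mathcal E(s,\nu\theta).\end{aligned}$$
The last step is Tate's local functional equation for $\mathbf e(-y)1_{\mathfrak p^{-c}\mathfrak d^{-1}}(y)$, whose Fourier transform is $1_{1+\mathfrak p^c}/\mathrm{vol}(\mathfrak p^c)$.

Compute $\Psi$ in the coordinates $a(y)\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$. The integral over $y$ is supported on $x\in\varpi^c\mathcal O^\times$, and it is constant there by $A(\mathcal O)$-invariance. So $\Psi(W_0,W^*)=Cq^{-c}\xi(\varpi)^{-c}Z(\xi)$, with $C$ depending only on measures. By invariance of the pairing, $\langle W_0,W^*\rangle=Z(|\cdot|)$. The quotient is $C\,\mathcal E(s,\nu\theta)/\mathcal E(1,\nu)$. ∎

## 4. A Jacquet–Zagier formula at $s=1$

Fix $\psi$. Let $S$ be a finite set of finite places prime to $p$, containing all those where $\pi$, $\psi$ or $F/\mathbb Q$ ramifies. For $\chi\in\hat\Gamma$ put $\theta=\psi\chi$ and $\xi=\theta|\cdot|^s$. We have $\theta_i(-1)=1$ because $\Gamma$ is torsion-free. Choose one $c$ that works for all $i$. From now on $I_m$ denotes the product of the local groups.

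### 4.1. The data

At each $v\in S$ choose any test function $f_v$ and any Schwartz function $\Phi_v$ on $F_v^2$. At the other $v\nmid p\infty$ let $\Phi_v=1_{\mathcal O_v^2}$. Choose a tame level $J=\prod J_v$, maximal outside $S$, under which the $f_v$ are bi-invariant.

Let $f_\infty$ be a pseudo-coefficient of $\pi_\infty$, finite under the maximal compact subgroup [ClD]. On generic irreducible representations its trace is $1$ at $\pi_\infty$ and $0$ otherwise. Its regular orbital integrals vanish unless $\gamma$ is elliptic at every real place, in which case
$$\int_{\bar G(F_\infty)}f_\infty(g^{-1}\gamma g)\,dg=(-1)^d\,\mathrm{tr}\,V(\gamma^{-1}).\tag{5}$$

Choose a spherical Hecke function $f^S$ away from $Sp$ that has eigenvalue $1$ on $\pi$ and kills the following representations of central character $\omega$ and level $JI_1$:

- the other cuspidal $\pi'$ with $\pi'_\infty=\pi_\infty$, and the one-dimensional automorphic representations;
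- every $\pi'$ with $\pi'\cong\pi'\otimes\theta$ for some nontrivial $\theta\in\psi\hat\Gamma$.

The first set is finite, so strong multiplicity one applies. In the second, $\theta$ is quadratic, and there are at most two such $\theta$. For each, include a factor $T_v$ with $\theta(\varpi_v)=-1$ that does not kill $\pi$.

For $n\ge m$ put
$$f_n=f_\infty\otimes\bigotimes_if_{i,n}\otimes f^p,\qquad f^p=\bigotimes_{v\in S}f_v\otimes f^S.$$

Call a pure tensor *negligible* if:

- its archimedean component has zero trace on generic representations and zero regular orbital integrals;
- its components at $p$ are the $f_{i,n}$;
- its spherical part kills the self-twists listed above.

The next lemma adapts a device of Lindenstrauss and Venkatesh [LV].

**Lemma 4.** *One can choose $f^S$, independently of $c$ and $n$, so that $f_n$ plus a finite sum of negligible tensors acts on $L^2$ with cuspidal image.*

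*Proof.* Twist so that $\omega$ has finite order. The non-cuspidal spectrum is built from subquotients of representations $\mathrm{Ind}(\beta,\omega\beta^{-1})$. If $f_n$ does not kill such a representation, it has a $JI_1$-fixed vector. The conductor of $\beta$ then divides a fixed ideal $\mathfrak f$ supported on $S$, which we take divisible by the conductor of $\omega$.

Choose a principal prime $v=(b)$ outside $Sp$, with $b\gg0$ and $b\equiv1\pmod{\mathfrak f}$. Write $\beta_\sigma(x)=x^{s_\sigma}$ for $x>0$, and $b^{\mathbf s}=\prod\sigma(b)^{s_\sigma}$. Then $T_v$ acts on the induced representation by $q_v^{1/2}(b^{\mathbf s}+b^{-\mathbf s})$. Put
$$M(T,\mathbf s)=\prod_{\mathbf s'=(\pm s_\sigma)}\Big(T-q_v^{1/2}(b^{\mathbf s'}+b^{-\mathbf s'})\Big)=\sum_jM_j(\mathbf s)T^j.$$

Each $M_j$ is the Fourier transform of a finitely supported Weyl-invariant measure. By Arthur's multiplier theorem [Ar], there are test functions $f_{\infty,j}$ that act as $M_j(\mathbf s)f_\infty$ on representations of infinitesimal character $\mathbf s$. Replace $f_\infty\otimes f^S$ by $\sum_jf_{\infty,j}\otimes T_v^jf^S$. The resulting function kills the non-cuspidal spectrum.

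For $\pi$ we have $\mathbf s_\pi=((k_\sigma-1)/2)_\sigma$ and $|T_v(\pi)|<q_v+1$. When $\mathbf s'$ is parallel, $q_v^{1/2}(b^{\mathbf s'}+b^{-\mathbf s'})\ge q_v+1$. By Dirichlet's unit theorem, the same holds for all other $\mathbf s'$ after multiplying $b$ by a suitable unit. So $M(T_v(\pi),\mathbf s_\pi)\ne0$, and we scale $M$ to make this value $1$.

The function $f_{\infty,j}-M_j(\mathbf s_\pi)f_\infty$ has zero trace on all generic representations, hence on all tempered ones. Its regular orbital integrals therefore vanish. Taking $M(T_v,\mathbf s_\pi)f^S$ as the new $f^S$ proves the lemma. ∎

Let $\mathrm{Eis}(g,s)$ be the Eisenstein series of $\varphi=\bigotimes\varphi_v$. At $p$ we use the sections of §3. At real places we take $\varphi_v(g)=|\mathrm{Im}(g\sqrt{-1})|^s$. Elsewhere we take
$$\varphi_v(g)=\xi(\det g)\int_{F_v^\times}\Phi_v((0,z)g)\,\xi(z)^2\,d^\times z.$$
At finite places, $\mathcal O_v^\times$ and $\bar G(\mathcal O_v)$ have volume one.

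### 4.2. The terms

Let $f$ be $f_n$ or a negligible tensor.

**Spectral terms.** For cuspidal $\pi'$, let $k_{\pi'}(g)$ be the restriction to the diagonal of the kernel of $f$ on $\pi'$. The Rankin–Selberg method [J] gives
$$\mathcal I_{\pi'}(s):=\int_{\bar G(F)\backslash\bar G(\mathbb A)}k_{\pi'}(g)\,\mathrm{Eis}(g,s)\,dg=C_{\pi'}\prod_v\mathcal I_{\pi',v}(s),\qquad C_{\pi'}\ne0.$$
For $v\nmid p\infty$, the local factor is $L(s,\pi'_v\times\pi_v'^\vee\otimes\theta_v)$ times a Laurent polynomial in $X_v=\chi(\varpi_v)q_v^{-s}$. Outside $S$ this polynomial is just the Hecke eigenvalue of $f_v$.

At infinity and $s=1$, the Iwasawa decomposition shows that $\Psi$ is a nonzero constant times $\langle\ ,\ \rangle$. So $\mathcal I_{\pi',\infty}(1)$ is a nonzero constant times the archimedean trace.

Write $\mathcal I^\natural$ for the value of $\mathcal I(s)/L^{(p)}(s,\theta)$ at $s=1$. For $f=f_n$, Lemma 3 gives
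$$\lim_n\mathcal I_\pi^\natural=P(\chi)\prod_i\mathcal E(1,\nu_i\theta_i)\cdot L^{(p)}(1,\mathrm{Ad}\,\pi\otimes\theta).\tag{6}$$
Here $P\in\overline{\mathbb Q}_p[\Gamma]$ depends on the data $(f_v,\Phi_v)_{v\in S}$ but not on $c$.

A local $L$-factor is a finite sum of local zeta integrals, and any finite rank operator on $\pi_v$ is realized by a test function. Hence **there are finitely many choices of data whose elements $P$ sum to $1$.**

**Geometric terms.** By Lemma 2, a class $\gamma$ in $\bar G(F)$ can meet the support of $f$ only if its eigenvalue ratio has valuation $\pm n$ at each $\mathfrak p_i$. Then $K_\gamma=F[\gamma]$ is a quadratic étale algebra split at $p$. Let $\eta_\gamma$ be its character. The centralizer of $\gamma$ is the torus $T_\gamma=K_\gamma^\times/F^\times$.

Only finitely many classes meet the support, since $\mathrm{tr}^2/\det$ lies in $F$ and in a compact subset of $\mathbb A$. Represent each by a matrix $\left(\begin{smallmatrix}0&*\\1&*\end{smallmatrix}\right)$, and put
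$$\mathcal I_\gamma(s)=\int_{\bar G(\mathbb A)}f(g^{-1}\gamma g)\varphi(g)\,dg.$$
The function $f(g^{-1}\gamma g)$ is compactly supported modulo $T_\gamma(\mathbb A)$. Identify $K_\gamma$ with $F^2$ by $x\mapsto(0,1)x$. The integral of $\varphi$ over $T_\gamma(\mathbb A)$ is then dominated by a Tate integral, so $\mathcal I_\gamma(s)$ converges absolutely for $\mathrm{Re}\,s>1$.

At $v\nmid p\infty$ the local factor is a finite sum of Tate integrals for $K_{\gamma,v}$:
$$\int_{G(F_v)}f_v(g^{-1}\gamma g)\Phi_v((0,1)g)\xi(\det g)\,dg=L(s,\theta_v)L(s,\eta_{\gamma,v}\theta_v)P_{\gamma,v}(X_v).\tag{7}$$
Here $P_{\gamma,v}$ is a Laurent polynomial, equal to $1$ for almost all $v$.

At infinity, $\int_{T_\gamma(F_\infty)}\varphi_\infty(tg)\,dt$ converges for $\mathrm{Re}\,s>0$. At $s=1$ it is independent of $g$, because it is the invariant integral over $B\backslash G$. So the archimedean factor at $s=1$ is a multiple of the orbital integral. In particular it vanishes if $f$ is negligible or $K_\gamma$ is not a CM field.

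Let $\Sigma_n$ be the set of classes in $\bar G(F)$ for which $K_\gamma$ is a CM field and the eigenvalue ratio has valuation $\pm n$ at each $\mathfrak p_i$. For $\gamma\in\Sigma_n$, with $z_i$ as in Lemma 2, put
$$\Theta(\gamma)=\mathrm{tr}\,V(\gamma^{-1})\prod_i\lambda(t_i)^n\omega_i(z_i)^{-1}.$$
This is integral and lies in a fixed finite extension of $\mathbb Q_p$. Indeed, the highest weight contributes a unit because $\hat\omega$ is unit-valued, and the other weights contribute terms of positive valuation.

**Lemma 5.** *There are a finite extension $E/\mathbb Q_p$ and an integer $M$, independent of $n$ and $\gamma\in\Sigma_n$, such that for $f=f_n$*
$$\mathcal I_\gamma^\natural=b_\gamma(\chi)\,L^{(p)}(1,\eta_\gamma\theta),\qquad b_\gamma\in p^{-M}\mathcal O_E[\Gamma].\tag{8}$$
*The element $b_\gamma$ does not depend on $c$.*

*Proof.* At a real place, the average of $\varphi_v(tg)$ over the compact torus at $s=1$ is $|\Delta|_v^{1/2}/2$. To see this, take $g\sqrt{-1}$ to be the fixed point of $\gamma$. By (5) and Lemma 2, the places dividing $p\infty$ contribute
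$$(-2)^{-d}\,\Theta(\gamma)\prod_i\theta_i(\sqrt\Delta)\prod_{v\mid p\infty}|\Delta|_v^{1/2}.$$
By the product formula, the last product is the square root of a rational number prime to $p$. All such square roots are units in one finite extension of $\mathbb Q_p$.

It remains to bound the $P_{\gamma,v}$. Choose a compact open subgroup $J'_v$ fixing $f_v$, $\Phi_v$ and $\psi_v\circ\det$, with $J'_v=G(\mathcal O_v)$ outside $S$. Expand the left side of (7) over $G(F_v)/J'_v$. This gives a Laurent series in $X_v$. Each coefficient is $\mathrm{vol}(J'_v)$ times a finite sum of products of values of $f_v$, $\Phi_v$ and $\psi_v$.

These values are bounded and lie in a fixed $E$. They are integral outside a finite set of places independent of $\gamma$. Multiplying by the inverse $L$-factors preserves the bounds, and $q_v$ is a $p$-adic unit. ∎

### 4.3. The identity

**Proposition 6.** *If $\theta_i\ne1$ for all $i$ and $n\ge m$, then for $f=f_n$*
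$$\mathcal I_\pi^\natural=\sum_{\gamma\in\Sigma_n}\mathcal I_\gamma^\natural.$$

*Proof.* Let $\tilde f$ be the function with cuspidal image from Lemma 4, and extend the notation $\mathcal I$ to it by linearity. Put $k(g)=\sum_{\gamma\in\bar G(F)}\tilde f(g^{-1}\gamma g)$. Then $k=\sum_{\pi'}k_{\pi'}$ is a cuspidal kernel, so $\sum|k_{\pi'}|$ is rapidly decreasing. For $\mathrm{Re}\,s>1$, unfolding gives the absolutely convergent identity
$$\sum_{\pi'}\mathcal I_{\pi'}(s)=\int_{\bar B(F)\backslash\bar G(\mathbb A)}k(g)\varphi(g)\,dg.$$

Write $k=k_B+k'$, where $k_B$ is the sum over $\gamma\in\bar B(F)$. The members of a contributing class that lie outside $\bar B(F)$ form one free $\bar B(F)$-orbit. So $k'$ contributes $\sum_\gamma\mathcal I_\gamma(s)$, with absolute convergence. It follows that $k_B\varphi$ is integrable too.

All contributing elements are regular semisimple, so the constant term of $k_B$ is
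$$k_B^0(g)=\sum_{1\ne a\in\bar A(F)}\int_{N(\mathbb A)}\tilde f(g^{-1}u^{-1}aug)\,du.$$
It satisfies $k_B^0(a(y)g)=|y|k_B^0(g)$. Thus the integrable function $k_B^0\varphi$ transforms by a character of the noncompact group $F^\times\backslash\mathbb A^\times$, and must vanish. Hence
$$\sum_{\pi'}\mathcal I_{\pi'}(s)=\sum_\gamma\mathcal I_\gamma(s).$$

Each geometric term is holomorphic at $s=1$, because $\theta$ and $\eta_\gamma\theta$ are nontrivial at $p$. Each spectral term is holomorphic there too, because the self-twists have been killed. The spectral sum converges uniformly on a small circle around $s=1$. By Cauchy's formula we may evaluate it termwise at $s=1$.

At $s=1$, the archimedean factors remove the negligible tensors, the non-CM classes, and the $\pi'$ with $\pi'_\infty\ne\pi_\infty$. The function $f^S$ removes the remaining $\pi'\ne\pi$. Finally, divide by $L^{(p)}(1,\theta)\ne0$. ∎

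## 5. The cyclotomic derivative

Combine (6), (8) and Proposition 6, and multiply by $\prod_i\mathcal E(1,\theta_i)$. Since $\eta_\gamma$ is trivial at $p$, we obtain
$$P(\chi)\,\mathbf L(1,\mathrm{Ad}\,\pi\otimes\psi\chi)=\lim_n\mathcal S_n(\chi),\qquad\mathcal S_n=\sum_{\gamma\in\Sigma_n}b_\gamma\,\mathcal G_{K_\gamma,\psi}.\tag{9}$$
This holds for every $\chi\in\hat\Gamma$, since both sides are zero if some $\theta_i=1$.

By Lemmas 1(a) and 5, the elements $H\mathcal S_n$ lie in the compact set $p^{-M}\mathcal O_E[[\Gamma]]$. By (9) they have only one cluster point, so they converge. Evaluation at characters is continuous on this set, and so are the Taylor coefficients at the trivial character.

Hence $\mathcal S=\lim_n\mathcal S_n\in\Lambda$ interpolates the left side of (9), and it inherits the vanishing in Lemma 1(b). Summing over choices of data with $\sum P=1$ proves **Theorem A(i)**. For any choice of data we then have $\mathcal S=P\mathcal G_\psi$.

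From now on take $\psi=1$ and $\Phi_v=1_{\mathcal O_v^2}$. Let $J$ be the tame newform level of $\pi$, and let $f_v$, for $v\in S$, project onto the $J_v$-invariants. Then $f^p$ acts on the tame part of $\pi$ as an idempotent of rank one, so $\lim_n\mathrm{tr}\,\pi(f_n)=1$. For $\gamma\in\Sigma_n$ put
$$m_\gamma=\int_{T_\gamma(F)\backslash\bar G(\mathbb A)}f_n(g^{-1}\gamma g)\,dg.$$
By Lemma 2 this is independent of $c$.

**Proposition 7.** *The first equality in (2) holds.*

*Proof.* Take $\chi=1$ and $c=1$. The section $\varphi$ is nonnegative for real $s$. So $\mathrm{Eis}(g,s)/L^{(p)}(s,1)$ tends to a constant $\varrho>0$ as $s\to1$. Hence $\mathcal I_\pi^\natural=\varrho\,\mathrm{tr}\,\pi(f_n)$.

An elliptic class does not meet $\bar B(F)$. So $\mathcal I_\gamma(s)$ is the integral of $\mathrm{Eis}$ against the compactly supported part of the kernel belonging to that class. This gives $\mathcal I_\gamma^\natural=\varrho\,m_\gamma$.

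Formulas (6) and (8), which are also valid for $\theta=1$, now give
$$P(1)\mathbf L^*(\mathrm{Ad}\,\pi)=\varrho',\qquad b_\gamma(1)\mathbf L^*(\eta_\gamma)=\varrho'm_\gamma,$$
with the same constant $\varrho'\ne0$.

Take the coefficient of $(s-1)^r$ in $P\mathcal G_1=\lim_n\mathcal S_n$, and apply Lemma 1(c):
$$P(1)\frac{L_p^{(r)}(1,\mathrm{Ad}\,\pi)}{r!}=\lim_n\sum_\gamma b_\gamma(1)\mathbf L^*(\eta_\gamma)\mathcal L(K_\gamma)=\varrho'\lim_n\sum_\gamma m_\gamma\mathcal L(K_\gamma).$$
Dividing by $\varrho'=P(1)\mathbf L^*(\mathrm{Ad}\,\pi)$ finishes the proof. ∎

## 6. The weight derivative

In this section $d$ is even, and we prove the second equality in (2). The plan is to construct one continuous function $\mathsf v$ on a compact space. Its average over each CM orbit will be the Gross regulator, and its average against $\pi$ will be $\mathcal L(\pi)$.

### 6.1. Hida theory

Let $D$ be the totally definite quaternion algebra over $F$ that is split at all finite places. Identify $(D\otimes\mathbb A_f)^\times$ with $G(\mathbb A_f)$. With $\mathcal O_p=\prod\mathcal O_i$, define the profinite sets
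$$Y=D^\times Z(\mathbb A_f)\backslash G(\mathbb A_f)/JN(\mathcal O_p),\qquad X=Y/a(\mathcal O_p^\times).$$

Take $E$ large enough. Let $\mathcal C$ be the space of continuous $E$-valued functions on $D^\times\backslash G(\mathbb A_f)/JN(\mathcal O_p)$ with central character $\hat\omega$. Let $\mathcal C_\lambda$ be the subspace on which $a(\mathcal O_p^\times)$ acts through $\lambda$. On $\mathcal C$ put
$$U_i\phi(g)=\sum_{x\in\mathcal O_i/\mathfrak p_i}\phi\big(g\left(\begin{smallmatrix}\varpi_i&x\\0&1\end{smallmatrix}\right)\big),\qquad U=\prod_iU_i,\qquad e=\lim_nU^n.$$

Let $\mathcal M_m$ be the space of classical forms $\Phi:G(\mathbb A_f)/JI_m\to V^\vee$ that are $D^\times$-equivariant and have central character $\omega$. Let $v_\lambda$ be a highest weight vector. Sending $\Phi$ to $g\mapsto\langle\Phi(g),g_pv_\lambda\rangle$ defines a map $\mathcal M_m\to\mathcal C_\lambda$. It commutes with the tame Hecke operators, with the $U_i$ normalized as in (Ord), and with multiplication by $I_m$-invariant functions on $X$.

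We use two results of Hida theory.

**(H1)** *Control* [H1]. The map $e\mathcal M_m\to e\mathcal C_\lambda$ is an isomorphism for $m\ge1$.

By Jacquet–Langlands, $f^pe$ is therefore a continuous idempotent of rank one on $\mathcal C_\lambda$. Write it as $\phi\otimes\phi^*$. Then $\phi^*(\phi)=1$, $U_i\phi=\alpha_i\phi$ and $\phi^*U_i=\alpha_i\phi^*$.

**(H2)** *Galois representations* [H2]. Let $\epsilon^2=0$ and $\kappa\in\mathrm{Hom}(F_p^\times,E)$. Suppose $\phi+\epsilon\phi'\in\mathcal C[\epsilon]$ is a Hecke eigenvector away from $Sp$, on which
$$a(u)\text{ acts by }\lambda(a(u))(1+\epsilon\kappa(u))\quad(u\in\mathcal O_p^\times),\qquad U_i\text{ acts by }\alpha_i(1+\epsilon\kappa(\varpi_i)).\tag{10}$$
Then $\rho_\pi$ has a deformation to $E[\epsilon]$ with constant determinant, unramified outside $Sp$ and upper triangular at $p$. Its diagonal characters at $p$ are those of $\rho_\pi$ multiplied by $1\pm\epsilon\kappa$. In particular $\kappa\in\mathrm{gr}(\mathcal H)$.

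No residual hypothesis is needed in (H2). The trace, and the trace identities expressing local triangularity, interpolate from classical points. At $\pi$ itself, the representation is absolutely irreducible and its two local characters are distinct.

Choose continuous functions $\ell_j:Y\to\mathbb Q_p$ with
$$\ell_j(y\,a(u))=\ell_j(y)+\log_j(u)\qquad(u\in\mathcal O_p^\times).$$
They exist because $Y$ is a finite disjoint union of quotients of $\bar I_1/N(\mathcal O_p)$ by finite groups. One averages $g\mapsto\log_j(g_{11}^2/\det g)$ over those groups.

The space of elements of $\mathcal C[\epsilon]$ of weight $\lambda(1+\epsilon\log_j)$ is $(1+\epsilon\ell_j)\mathcal C_\lambda[\epsilon]$. Its ordinary part is free over $E[\epsilon]$, with reduction $e\mathcal C_\lambda$. The generalized $1$-eigenspace of $f^S$ in it is therefore free of rank one.

A generator $\phi+\epsilon\phi'_j$ satisfies (10) for some $\kappa_j=\log_j-\sum_i\mathcal L_{ij}\mathrm{ord}_i$. By (H2), these numbers $\mathcal L_{ij}$ satisfy (1).

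### 6.2. A trace formula with a weight

For $\gamma\in\Sigma_n$ embed $K_\gamma$ in $D$. Choose $h\in G(F_p)$ diagonalizing $\gamma$ as in Lemma 2. For $g\in\bar G(\mathbb A_f^p)$ consider the map
$$y_g:F_p^\times\to Y,\qquad y_g(u)=g\,h\,a(u).$$
It factors through $F_p^\times/\Xi_g$, where $\Xi_g$ is the image of $T_\gamma(F)\cap g\bar Jg^{-1}$ under $x\mapsto x/\bar x$.

The group $\Xi_g$ consists of $p$-units of $K_\gamma$ of relative norm one. The quotient $O_g=F_p^\times/\mathcal O_p^\times\Xi_g$ is finite, because $T_\gamma(F)\backslash T_\gamma(\mathbb A_f)$ is compact. We call $y_g:O_g\to X$ a *$K_\gamma$-orbit*.

**Lemma 8.** *For each $\gamma\in\Sigma_n$ there is a measure $\mathbf m_\gamma$ on $X$ of total mass $m_\gamma$ which is a finite linear combination of counting measures on $K_\gamma$-orbits. For every continuous $\tau:X\to E$,*
$$\phi^*(\tau\phi)=\lim_n\sum_{\gamma\in\Sigma_n}\mathbf m_\gamma(\tau).$$

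*Proof.* Suppose first that $\tau$ is $I_m$-invariant. Let $f_{n,f}$ be the finite part of $f_n$. Integrating the kernel over the diagonal of the compact quotient gives
$$\mathrm{tr}(\tau f^pU^n\mid\mathcal M_m)=\sum_\gamma\mathbf m_\gamma(\tau),$$
$$\mathbf m_\gamma(\tau):=\mathrm{tr}\,V(\gamma^{-1})\int_{T_\gamma(F)\backslash\bar G(\mathbb A_f)}f_{n,f}(g^{-1}\gamma g)\tau(g)\,dg.$$
The relevant classes of $D^\times/F^\times$ correspond to $\Sigma_n$, since the quadratic subfields of $D$ are exactly the CM extensions of $F$. Corresponding elements are conjugate in $\bar G(\mathbb A_f)$. Since $d$ is even, (5) gives $\mathbf m_\gamma(1)=m_\gamma$.

By Lemma 2,
$$\mathbf m_\gamma(\tau)=\Theta(\gamma)\,\mathrm{vol}(\bar J)\sum_{g\in T_\gamma(F)\backslash\bar G(\mathbb A_f^p)/\bar J}\frac{f^p(g^{-1}\gamma g)}{\#(\Xi_g\cap\mathcal O_p^\times)}\sum_{u\in O_g}\tau(y_g(u)).$$
This is independent of $m$ and has the stated form.

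The groups $\Xi_g\cap\mathcal O_p^\times$ embed in the stabilizers attached to the finite class set of $D$, so their orders are bounded. Hence the measures $\mathbf m_\gamma$ are $p$-adically bounded, uniformly in $\gamma$ and $n$. By the ultrametric inequality, so are their sums.

The traces tend to $\mathrm{tr}(\tau f^pe\mid\mathcal M_m)=\phi^*(\tau\phi)$. This proves the formula for locally constant $\tau$. The uniform bound extends it to continuous $\tau$. ∎

### 6.3. The function $\mathsf v$

Since $t_iN(\mathcal O_p)t_i^{-1}\subset N(\mathcal O_p)$, the maps $R_i(y)=yt_i^{-1}$ are well defined on $Y$ and on $X$. They commute with each other. For a continuous function $\tau$, viewed as a multiplication operator,
$$\tau\,U_i=U_i\,(\tau\circ R_i).\tag{11}$$
Define continuous functions on $X$ by
$$c_{ij}=\ell_j\circ R_i-\ell_j+\log_j(\varpi_i),$$
$$\mathsf v=\sum_{\sigma\in S_r}\mathrm{sgn}(\sigma)\prod_{j=1}^rc_{\sigma(j),j}\circ R_{\sigma(j+1)}\cdots R_{\sigma(r)}.$$

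**Lemma 9.** *Let $M$ be a module over the ring of continuous functions $X\to E$, with commuting operators $U_i$ satisfying (11). Let $\phi,\phi_1,\dots,\phi_r\in M$. Let $\phi^*$ be a linear form with $\phi^*(\phi)=1$ and $\phi^*U_i=\alpha_i\phi^*$, where $\alpha_i\ne0$. Suppose that, for some scalars $L_{ij}$,*
$$U_i(c_{ij}\phi)=\alpha_iL_{ij}\phi-(U_i-\alpha_i)\phi_j\qquad\text{for all }i,j.\tag{12}$$
*Then $\phi^*(\mathsf v\phi)=\det(L_{ij})$.*

*Proof.* Tensor $M$ with the exterior algebra on $x_1,\dots,x_r$, and put
$$\mathsf Q=\sum_ix_i(U_i-\alpha_i),\qquad\partial_j=\sum_ix_iU_ic_{ij},\qquad\mathsf a_j=\sum_ix_i\alpha_iL_{ij}.$$
The function $c_{ij}+c_{kj}\circ R_i=\ell_j\circ R_kR_i-\ell_j+\log_j(\varpi_i\varpi_k)$ is symmetric in $i$ and $k$. Together with (11), this gives $\mathsf Q\partial_j+\partial_j\mathsf Q=0$. So each $\partial_j$ preserves the image of $\mathsf Q$.

By (12), $\partial_j\phi=\mathsf a_j\phi-\mathsf Q\phi_j$. The $\mathsf a_k$ anticommute with $\mathsf Q$ and with the $\partial_j$. Hence
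$$\partial_1\cdots\partial_r\phi\equiv\mathsf a_1\cdots\mathsf a_r\phi\pmod{\mathrm{im}\,\mathsf Q}.$$
By (11), the left side is $x_1\cdots x_r\,U(\mathsf v\phi)$. The right side is $x_1\cdots x_r\prod_i\alpha_i\cdot\det(L_{ij})\phi$. Apply $\phi^*$, which kills the image of $\mathsf Q$, and cancel $\prod_i\alpha_i$. ∎

**Proposition 10.** *If $d$ is even, then $\lim_n\sum_{\gamma\in\Sigma_n}m_\gamma\mathcal L(K_\gamma)=\mathcal L(\pi)$.*

*Proof.* We apply Lemma 9 twice.

*The automorphic side.* Take $M=\mathcal C_\lambda$ and $\phi_j=\ell_j\phi-\phi'_j$, which lies in $\mathcal C_\lambda$. By (11) and (10),
$$\begin{aligned}U_i(c_{ij}\phi)&=-(U_i-\alpha_i)(\ell_j\phi)+\alpha_i\log_j(\varpi_i)\phi\\&=-(U_i-\alpha_i)\phi_j+\alpha_i\big(\log_j(\varpi_i)-\kappa_j(\varpi_i)\big)\phi.\end{aligned}$$
The last bracket equals $\mathcal L_{ij}$. So $\phi^*(\mathsf v\phi)=\mathcal L(\pi)$.

*The CM side.* Take a $K$-orbit $y_g:O_g\to X$. Let $M$ be the space of functions on $O_g$, with $U_i$ acting as translation by $\varpi_i$. Then (11) holds. Let $\phi=1$ and $\alpha_i=1$, and let $\phi^*$ be the average. Put
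$$\phi_j(u)=\ell_j(y_g(u))-\kappa_j^K(u).$$
This is invariant under $\mathcal O_p^\times$. It is invariant under $\Xi_g$ because (3) vanishes on $p$-units of relative norm one. So $\phi_j\in M$, and
$$\begin{aligned}(U_ic_{ij})(u)&=\ell_j(y_g(u))-\ell_j(y_g(u\varpi_i))+\log_j(\varpi_i)\\&=\mathcal L_{ij}(K)-\big((U_i-1)\phi_j\big)(u).\end{aligned}$$
Thus the average of $\mathsf v$ over any $K$-orbit is $\mathcal L(K)$. It follows that $\mathbf m_\gamma(\mathsf v)=m_\gamma\mathcal L(K_\gamma)$.

Now apply Lemma 8 with $\tau=\mathsf v$. ∎

## 7. Conclusion

**Proof of Theorem A(ii).** For even $d$, combine Propositions 7 and 10.

For odd $d$, choose a totally real quadratic extension $F'/F$ in which every $\mathfrak p_i$ is inert and some finite prime away from $p$ ramifies. Let $\eta$ be its character. The groups $\Gamma$ of $F$ and $F'$ are then canonically identified. The base change $\pi'$ is cuspidal and non-CM. It satisfies (Ord), with $\nu_i'=\nu_i\circ N$. So the theorem holds for $\pi'$.

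Corestriction maps $\mathcal H_{F'}$ to $\mathcal H_F$. On graded pieces it is restriction from $F_p'^\times$ to $F_p^\times$, which sends $\log_j'$ to $2\log_j$ and $\mathrm{ord}_i'$ to $\mathrm{ord}_i$. Hence the matrix in (1) exists for $\pi$, and
$$\mathcal L(\pi')=2^r\mathcal L(\pi).$$

By inductivity of local factors, there is a constant $C\ne0$, independent of $s$ and $\chi$, with
$$\mathbf L(s,\mathrm{Ad}\,\pi'\otimes\chi\circ N)=C\,\mathbf L(s,\mathrm{Ad}\,\pi\otimes\chi)\,\mathbf L(s,\mathrm{Ad}\,\pi\otimes\eta\chi).$$
By Theorem A(i), the same factorization holds for the $p$-adic $L$-functions. Since $\eta_i\ne1$ for all $i$,
$$L_p(1,\mathrm{Ad}\,\pi\otimes\eta)=\mathbf L(1,\mathrm{Ad}\,\pi\otimes\eta)\ne0.$$
Since $q_i'=q_i^2$,
$$\mathbf L^*(\mathrm{Ad}\,\pi')=2^{-r}C\,\mathbf L^*(\mathrm{Ad}\,\pi)\,\mathbf L(1,\mathrm{Ad}\,\pi\otimes\eta).$$
Dividing the formula for $\pi'$ by $C\,L_p(s,\mathrm{Ad}\,\pi\otimes\eta)$ gives the formula for $\pi$. ∎

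**Proof of Corollary B.** Here $\mathfrak b_i$ is an extension of the trivial character by the cyclotomic character. Its class is a nonzero multiple of the Kummer class of $Q_i$. By local duality, every element of $\mathrm{gr}(\mathcal H)$ vanishes at $Q_i$. So $\mathcal L_{ij}=\delta_{ij}\log_i(Q_i)/\mathrm{ord}_i(Q_i)$.

If $F_i=\mathbb Q_p$, then $\log_pQ_i\ne0$ because $Q_i$ is transcendental [BDGP]. Since $\mathbf L^*(\mathrm{Ad}\,\pi)\ne0$, the order of vanishing is exactly $r=[F:\mathbb Q]$. ∎
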